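\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\CO}{\mathcal O}
\newcommand{\CL}{\mathcal L}
\newcommand{\CE}{\mathcal E}
\newcommand{\CK}{\mathcal K}
\newcommand{\CT}{\mathcal T}
\newcommand{\cc}{\mathfrak c}
\newcommand{\eps}{\epsilon}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\HQ}{\operatorname{HQ}}
\newcommand{\QS}{\mathcal{QS}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\ev}{\mathrm{ev}}

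\begin{document}

\title[Finitely many periodic orbits and uniruledness]{From finitely many periodic orbits to uniruledness via quantum Steenrod powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53D40, 53D45, 37J46}
\keywords{Periodic orbits, Conley conjecture, Chance--McDuff conjecture, Steenrod powers, uniruled manifolds}

\begin{abstract}
A closed symplectic manifold carrying a Hamiltonian diffeomorphism with finitely many periodic points is expected to contain many holomorphic spheres. We prove that in dimensions up to six such a manifold is uniruled, provided that the periodic points are non-degenerate: for every compatible almost complex structure, a holomorphic sphere passes through every point. The same holds for weakly monotone $2n$-manifolds with minimal Chern number at least $n/2$. The diffeomorphism is not assumed to be a pseudo-rotation, and the symplectic form need not be monotone or rational.
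\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
This paper is concerned with the restrictions that a Hamiltonian diffeomorphism with finitely many periodic points imposes on the underlying manifold. We show that a closed symplectic six-manifold which admits such a map, with all iterates non-degenerate, is swept out by holomorphic spheres.

On many closed symplectic manifolds $(M,\omega)$ every Hamiltonian diffeomorphism has infinitely many periodic points. This statement, the Conley conjecture, holds whenever there is no class in $\pi_2(M)$ on which both $\omega$ and $c_1(TM)$ are positive, \cite{Ci,GG}. The Chance--McDuff conjecture asserts that its failure is always accompanied by holomorphic spheres; see \cite{GG:survey}. In all known examples much more is true: the manifold is uniruled. It is natural to expect this in general, and we think of that as the strong form of the conjecture. The difference is substantial. For instance, every blow-up of a Calabi--Yau manifold contains holomorphic spheres, but none is uniruled.

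The strong form has been established for \emph{pseudo-rotations}, the maps whose iterates all have the least number of fixed points allowed by Floer theory. \c Cineli, Ginzburg and G\"urel, \cite{CGG:St}, and Shelukhin, \cite{Sh:PR,Sh:PR2}, showed that a pseudo-rotation of a monotone manifold forces the quantum Steenrod square of the point class to be deformed; see also \cite{CGG}. Bai, Shelukhin, Wilkins and Xu, \cite{BSWX}, extended this to all primes and all closed symplectic manifolds. They also treated maps which are minimal for rational Floer homology and maps with only hyperbolic periodic points. One would like to reduce the general case to pseudo-rotations by means of the Hofer--Zehnder conjecture. However, the general results on that conjecture, \cite{Sh:HZ,AL}, require semisimple quantum cohomology, a condition which already implies uniruledness.

Our main result, Theorem \ref{thm:main}, makes no assumption on the number or the type of the orbits or on the Floer differential. It applies to all closed symplectic manifolds of dimension at most six and to all weakly monotone manifolds which are not monotone.

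Let us indicate the difficulty and the way around it. For a pseudo-rotation, the point class has a unique representative in the Floer complex. If $M$ is not uniruled, the Steenrod power of this class is divisible by a high power of the equivariant parameter $u$, and this is incompatible with the index of the leading orbit. When the differential is non-zero, the divisibility holds only up to a coboundary and gives no control of the leading orbit.

We therefore select a special representative. By the Smith inequality of \cite{Sh:HZ}, the differential is very small along the iterates of order $p^\nu$. In the limit the Floer complexes give rise to a finite-dimensional commutative algebra $V$, and the point class can be represented by a \emph{character} $\chi$ of $V$. Equivariant Floer cohomology becomes a lattice in $V((u))$, and the failure of divisibility is the order of the pole of $\chi$ on this lattice. Multiplicativity of $\chi$ and Poincar\'e duality cut the trivial bound on this order in half, which suffices when the minimal Chern number is at least $n/2$. For general six-manifolds a finer estimate is needed. It comes from a Floer theoretic counterpart of the following fact: the mod 3 Steenrod power of the coboundary of an odd class is divisible by $u^2$. Finally, a small pole forces the leading orbit to be elliptic and of a special kind, and zero energy products of its positive and negative iterates lead to a contradiction.

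\subsection{Main result: from finitely many orbits to uniruledness}
A Hamiltonian diffeomorphism is \emph{strongly non-degenerate} if all its iterates are non-degenerate.

\begin{Definition}
A closed symplectic manifold $(M,\omega)$ is \emph{uniruled} if, for every $\omega$-compatible almost complex structure $J$, every point of $M$ lies on a non-constant $J$-holomorphic sphere.
\end{Definition}

Let $N$ be the minimal Chern number of $M^{2n}$, with $N=\infty$ when $c_1(TM)$ vanishes on $\pi_2(M)$. Recall that $M$ is \emph{weakly monotone} if either $N\geq n-2$ or $M$ is monotone, i.e., $[\omega]=\lambda c_1(TM)$ on $\pi_2(M)$ with $\lambda\geq 0$; see \cite{HS}. This is automatic for $n\leq 3$.

\begin{Theorem}
\label{thm:main}
Let $(M^{2n},\omega)$ be a closed, connected, weakly monotone symplectic manifold with $n\leq 3$ or $2N\geq n$. If $M$ admits a strongly non-degenerate Hamiltonian diffeomorphism with finitely many periodic points, then $M$ is uniruled.
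\end{Theorem}

Since $n-2\geq n/2$ for $n\geq 4$, we obtain the following cases of the Conley conjecture.

\begin{Corollary}
Assume that $M$ is not uniruled, and that either $\dim M\leq 6$ or $M$ is weakly monotone but not monotone. Then every strongly non-degenerate Hamiltonian diffeomorphism of $M$ has infinitely many periodic points.
\end{Corollary}

This covers every smooth projective threefold of non-negative Kodaira dimension with an arbitrary K\"ahler form, e.g., all blow-ups of Calabi--Yau and abelian threefolds along points and curves. The criterion of \cite{Ci,GG} does not apply to any of these blow-ups.

\begin{Remark}
The proof gives a numerical statement: for the prime $p$ chosen in Section \ref{sec:conv}, one of the identities \eqref{eq:nonuni} fails. On the other hand, Theorem \ref{thm:main} falls short of the strong Chance--McDuff conjecture in general. It does not cover degenerate maps, manifolds which are not weakly monotone, or monotone manifolds with $n\geq 4$ and $2N<n$. Nor does it assert that the map is a pseudo-rotation.
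\end{Remark}

\section{Conventions and notation}
\label{sec:conv}
Let $M$ be as in Theorem \ref{thm:main}. We use $N$ only to grade Floer complexes by $\Z/2N$, and if $N=\infty$ we replace it by $n$. Fix a prime $p$ as follows:
\begin{itemize}
\item if $2N\geq n$, then $p$ is any odd prime not dividing $N$;
\item otherwise $n=3$ and $N=1$, and we take $p=3$.
\end{itemize}
Let $K$ be the algebraic closure of the universal Novikov field over $\F_p$, with variable $T$ and valuation $\val$, and let $K_0$ be its valuation ring. The valuation of a chain is the least valuation of its coefficients. The letter $C$ without a subscript denotes constants independent of the order of iteration.

Let $\varphi$ be a strongly non-degenerate map with finitely many periodic points, generated by $H\colon \R/\Z\times M\to\R$. Passing to an iterate, we may assume that every periodic point is fixed and that its orbit is either contractible or of infinite order in $\pi_1(M)$. From now on only the fixed points with contractible orbits are considered. We denote their number by $\ell$.

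For $k\in\Z\setminus\{0\}$, let $C_k$ be the Floer cochain complex of $kH_{kt}$ over $K_0$. It is free, with a basis formed by the iterates $x^k$ of the $\ell$ fixed points $x$. In the differential $d$ and in all other operations, a solution of topological energy $E$ is counted with the factor $T^E$. The degree is $|x^k|=\mu(\bar x^k)+n\in\Z/2N$, where $\bar x$ is any capping of $x$ and $\mu$ is the Conley--Zehnder index, normalized so that the unit has degree zero. We let $C_0$ be the Floer complex of a $C^2$-small Morse function. The cohomology of $C_k\otimes K$ is identified with the quantum cohomology $\HQ^*(M;K)$ by the PSS map.

The differential on $C_k$, $k\neq 0$, has rank $b=(\ell-\dim H^*(M;\F_p))/2$. Its non-zero elementary divisors are $T^{\beta_1},\ldots,T^{\beta_b}$, and the numbers $\beta_i>0$ are the \emph{bar lengths}. Set
\[
\beta(k)=\min\beta_i,\qquad \sigma(k)=\textstyle\sum\beta_i,
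\]
with $\beta(k)=\infty$ if $b=0$. Bar lengths are the same for $k$ and $-k$, and are Lipschitz in the Hofer metric, \cite{UZ}. Hence they are Lipschitz functions of $k$ and are bounded by $C|k|$.

Assume that $d\varphi_x$ has $2n_x$ eigenvalues on the unit circle. By the index iteration formula (see \cite{Lo,SZ}), there are irrational \emph{rotation numbers} $\alpha_1(x),\ldots,\alpha_{n_x}(x)$ such that, for all $k\neq 0$,
\begin{equation}
\label{eq:delta}
\mu(\bar x^k)+n=k\hat\mu(\bar x)+2\delta_k(x),\qquad
\delta_k(x)=\frac{n-n_x}{2}+\sum_{i=1}^{n_x}\{k\alpha_i(x)\}.
\end{equation}
Here $\hat\mu$ is the mean index and the braces denote the fractional part. Put $D=n(p-1)$ and
\begin{equation}
\label{eq:tau}
\tau_k(x)=p\delta_k(x)-\delta_{pk}(x)=\frac{(p-1)(n-n_x)}{2}+\sum_{i=1}^{n_x}\big\lfloor p\{k\alpha_i(x)\}\big\rfloor .
\end{equation}
Then $\tau_{-k}(x)=D-\tau_k(x)$.

\section{Preliminaries}
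In the first three subsections we collect the Floer theoretic input. The analysis behind it is the standard one for weakly monotone manifolds, with a fixed generic almost complex structure and small inhomogeneous perturbations; see \cite{HS} and, for the equivariant theory, \cite{AL,SW,Su}. In the last subsection we pass to the limit over the iterates.

\subsection{Products and continuation maps}
\label{sec:products}
We need operations whose effect on the valuation is bounded independently of the order of iteration, and so we specify the Floer data.

Let $\Sigma$ be the Riemann sphere with an output puncture at $\infty$ and finitely many input punctures. Each puncture carries an asymptotic marker and an integer \emph{weight}. A \emph{phase function} is a rational function $F$ without poles in $\Sigma$ such that $F\sim cw^k$ with $c>0$ on each end of weight $k$. Here $w=e^{2\pi(s+it)}$ is a cylindrical coordinate compatible with the marker. The number of zeros of $F$ in $\Sigma$ is the output weight minus the sum of the input weights. We will repeatedly use the following observation.
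\begin{itemize}
\item[(C)] For fixed punctures, markers and weights, the phase functions form a convex set. By Lagrange interpolation, this set is non-empty when the number of zeros is at least the number of inputs.
\end{itemize}

Set $\phi=\arg F/2\pi$ and consider the Hamiltonian one-form $fH_\phi\,d\phi$. Here $f$ is a cut-off function, equal to $0$ near the zeros of $F$ and to $1$ on the ends, such that $\int|df\wedge d\phi|$ is less than the number of zeros plus one. Such $f$ exist and form a convex set. Far out on an end of weight $k$ we adjust $\phi$ to be exactly $kt$, and on ends of weight zero we turn on the small Morse function. Apart from this last term, the curvature is $H_\phi\,df\wedge d\phi$. Therefore, any family of such data defines an operation which lowers the valuation by at most a constant depending on $H$ and on the numbers of zeros and punctures, but not on the weights. We call such operations \emph{bounded}. Gluing two data with a long neck gives an arbitrarily small perturbation of a datum of the same kind.

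The function $w^k(1+w)$ on the cylinder defines the continuation map
\[
\cc\colon C_k\otimes K\to C_{k+1}\otimes K .
\]
It induces the identity on $\HQ^*(M;K)$. By the usual Hofer estimate, it is a homotopy equivalence with bounded inverse and bounded homotopies. A phase function without zeros on the pair of pants defines the product $*$, of weights $(k,l)\mapsto k+l$. The products are associative, graded-commutative and compatible with $\cc$ up to bounded homotopies. Indeed, after composing with a fixed power of $\cc$, this follows from (C) and the connectedness of the space of punctured spheres with markers. The product followed by integration over $M$ is the Poincar\'e duality pairing of $C_{-k}$ with $C_k$.

When $F$ has no zeros and the weights are non-zero, the connection is flat. The operation is then defined over $K_0$, and only the constant solutions contribute to it modulo $T^\hbar$ for some $\hbar>0$. A constant pair of pants of index zero is regular; see \cite[Lemma 3.1 and Cor.\ 3.2]{CGG}. (The reason is the energy identity for the linearized flat equation, which does not involve the signs of the weights.) Thus, for $k$, $l$ and $k+l$ non-zero,
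\begin{equation}
\label{eq:localprod}
x^k*x^l=\pm x^{k+l}+\ldots\quad\text{whenever}\quad \delta_k(x)+\delta_l(x)=\delta_{k+l}(x).
\end{equation}
Here and below the dots stand for terms of positive valuation.

\subsection{Equivariant pair-of-pants product}
\label{sec:equiv}
Let $u$ and $\theta$, of degrees two and one, be the generators of $H^*(B\Z_p;\F_p)$, where $\Z_p=\Z/p$. The $\Z_p$-equivariant Floer complex $E_{pk}$ of $\varphi^{pk}$ is a free $K_0[[u]]$-module with basis $x^{pk}$, $\theta x^{pk}$. Modulo $u$, its differential $d_\eq$ is block triangular with diagonal blocks $\pm d$. The class $\theta$ acts by a chain map which sends $x^{pk}$ to $\pm\theta x^{pk}$ modulo $u$ and has square zero on cohomology. Setting $u=\theta=0$ gives a chain map $r\colon E_{pk}\to C_{pk}$.

The phase function $z^{pk}(z^p-1)^l$ is $\Z_p$-invariant. Inserting a cocycle $v\in C_l$ at each root of unity, we obtain an operation
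\[
Q_v\colon E_{pk}\to E_{p(k+l)} .
\]
This is the operation $Q\Sigma$ of Seidel and Wilkins, \cite{SW}, with Floer rather than Morse inputs. Omitting the puncture at the origin gives the equivariant pair-of-pants power $P(v)\in E_{pl}$ of \cite{Se,ShZ}. On cohomology modulo $u$-torsion, $P$ is additive and $P(\lambda v)=\lambda^pP(v)$. The cylinder with two inputs gives a pairing $\langle\,,\rangle$ of $E_{-pk}$ with $E_{pk}$, in whose values we always set $\theta=0$. It satisfies $\langle uy,z\rangle=u\langle y,z\rangle=-\langle y,uz\rangle$.

The chain level product is defined on all of $C_k^{\otimes p}$, and its leading term was computed in \cite[Prop.\ 6.7]{Se} for $p=2$ and in \cite{ShZ} for all $p$. For $k\neq 0$, we have
\begin{equation}
\label{eq:localP}
P(x^k)=c\,u^{\tau_k(x)}x^{pk}+\ldots,\quad c\in\F_p^\times,
\qquad\quad
\langle x^{-pk},y^{pk}\rangle=\pm\delta_{xy}+\ldots .
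\end{equation}

The next lemma is a form of Shelukhin's Smith inequality, \cite{Sh:HZ}; see \cite{AL,Su} for the weakly monotone case.

\begin{Lemma}
\label{lem:Smith}
For $k\neq0$, the differential of $E_{pk}$ has rank $2b$. Its entries are divisible by $T^{p\beta(k)}$ and its minors of size $2b$ are divisible by $T^{2p\sigma(k)}$. In particular, $\beta(pk)\geq p\beta(k)$ and $\sigma(pk)\geq p\sigma(k)$.
\end{Lemma}

\begin{proof}
By \cite[Sect.\ 7]{Sh:HZ}, the Tate complex of $C_k^{\otimes p}$ is homotopy equivalent to a free complex of rank $2\ell$ with elementary divisors $T^{p\beta_i}$, each taken twice. The equivariant product maps this complex to $E_{pk}[u^{-1}]$. By \eqref{eq:localP}, the map is an isomorphism modulo a small power of $T$, and hence modulo every power of $T$. This proves the assertions on $d_\eq$. The inequalities follow by setting $u=0$.
\end{proof}

\subsection{Quantum Steenrod power}
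The equivariant PSS map is linear over $u$ and $\theta$, reduces to the ordinary one under $r$, and lowers the valuation on $E_{pk}$ by at most $C|k|$. It identifies $P$ with the quantum Steenrod power $\QS$; see \cite{Wi} for $p=2$ and \cite{BX,BSWX} in general.

Let $\varpi\in H^{2n}(M)$ be the point class and let $\eps(a)=\int_M \varpi*a$ be the $H^0$-component of $a\in\HQ^*(M;K)$. If $M$ is not uniruled, then
\begin{equation}
\label{eq:nonuni}
\eps(a*a')=\eps(a)\eps(a'),\qquad \eps(\QS(a))=\eps(a)^p,\qquad \QS(\varpi)=\pm u^D\varpi .
\end{equation}
Indeed, these identities hold classically, and each quantum correction counts spheres through a prescribed point. By Gromov compactness, the moduli space in any given non-zero class is empty for data close to a structure $J$ with no spheres through that point.

\emph{For the rest of the paper we assume \eqref{eq:nonuni}.} Our goal is to reach a contradiction.

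Let $e$ be the unit of the local factor of $\HQ^{\ev}(M;K)$ on which $\eps\neq0$. The group of $N$-th roots of unity acts on even classes by $a\mapsto\zeta^{|a|/2}a$ and preserves $\eps$. Hence $e$ has degree zero. For $k>0$, let $c(k)$ be the supremum of the valuations of the cocycles in $C_k\otimes K$ representing $e$. This sequence is superadditive and $|c(k)|\leq Ck$, so that $c(k)/k$ converges. Adding a constant to $H$, we can make the limit equal to zero. Thus there are cocycles
\begin{equation}
\label{eq:gk}
g_k\in C_k\otimes K\ \text{ of degree zero with }\ [g_k]=e\ \text{ and }\ \val g_k\geq -o(k).
\end{equation}
We write $e=g_0$ for a fixed representative in $C_0\otimes K$. Moreover,
\begin{equation}
\label{eq:epsint}
\eps(z)\in K_0\quad\text{for every cocycle } z\in C_k,\ k>0 .
\end{equation}
To see this, we may assume that $z$ is even. For large $s$, the cocycle $e*z^{p^s}$ represents $\eps(z)^{p^s}e$. If $\eps(z)\neq 0$, this gives $c(p^sk)\geq -p^s\val\eps(z)-C$, and \eqref{eq:epsint} follows as $s\to\infty$.

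\subsection{The limit over the iterates}
Fix a non-principal ultrafilter on the set of positive integers $\nu$. Limits in $\nu$ are taken along it, and sequences which agree on a set from the ultrafilter are identified. A sequence $(a_\nu)$ in $K$ is \emph{tame} if $\lim p^{-\nu}\val a_\nu\geq0$, and \emph{negligible} if this limit is positive. The same terms apply to sequences of chains and of matrices.

Tame sequences form a valuation ring $\CO$, whose maximal ideal consists of the negligible ones. Its residue field $\kappa$ is algebraically closed and contains $K$. The images of the sequences in $K_0$ form a valuation ring $\kappa_0\subset\kappa$, whose maximal ideal comes from the sequences of positive valuation. A sequence of power series in $u$ is treated coefficientwise.

A sequence of integers $k=(k_\nu)$ has \emph{slope} $j\in\Z$ if $k_\nu=jp^\nu+O(1)$. It determines complexes $C_k\otimes\CO$ and $C_k\otimes\kappa$. Bounded operations are defined over $\CO$. Therefore, up to continuation maps, the space
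\[
V_j=H(C_k\otimes\kappa)
\]
depends only on the slope $j$. The sum $\bigoplus_jV_j$ is an associative algebra, commutative in the $\Z/2$-graded sense, and we write its product by juxtaposition. We have $\dim V_j\leq \ell$ and $V_0=\HQ^*(M;\kappa)$. The pairing $\int vv'$ of $V_{-j}$ with $V_j$ is perfect.

For $j\geq0$, let $Z_j\subset V_j$ be the image of the cocycles of $C_k\otimes\CO$. By \eqref{eq:epsint}, $\eps$ is tame on tame cocycles and negligible on negligible ones. Hence it induces a multiplicative functional $\eps\colon\bigoplus_{j\geq0} Z_j\to\kappa$. The cocycles $e*g_{p^\nu}$ define an element
\[
g\in Z_1\quad\text{with}\quad |g|=0,\quad eg=g,\quad \eps(g)=1 .
\]

Now fix a sequence $k$ of slope one, and let $L_j$ be the quotient of $H(E_{pjk}\otimes\kappa)$ by the image of $\theta$. We have maps $P\colon V_j\to L_j$ and $r\colon L_j\to V_{pj}$, and also $Q_v\colon L_j\to L_{i+j}$ for $v\in V_i$. For even classes $v$ and $v'$,
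\begin{equation}
\label{eq:Q}
Q_vP(v')=P(vv'),\qquad rP(v)=v^p,\qquad r(Q_vy)=v^p\,r(y),
\end{equation}
and, when $v\in V_{-j}$ and $v'\in V_j$,
\begin{equation}
\label{eq:pair0}
\langle P(v),P(v')\rangle=\int\QS(vv').
\end{equation}
These are the usual gluing relations; cf.\ \cite[Sect.\ 1]{SW}. For the first identity and for \eqref{eq:pair0}, one lets the two free orbits of inputs collide.

Let $\Fr$ be the Frobenius map acting on the coefficients of $\kappa((u))$. We extend $P$ to $V_j((u))$ by $P(\sum v_iu^i)=\sum u^iP(v_i)$.

\begin{Lemma}
\label{lem:lattice}
Let $j=\pm p^s$ with $s\geq0$.
\begin{itemize}
\item[(i)] The orbits $x^{jk}$ form a basis of $V_j$, and the orbits $x^{pjk}$ form a basis of $L_j$ over $\kappa[[u]]$. The map $r$ identifies $L_j/uL_j$ with $V_{pj}$, and $P\colon V_j((u))\to L_j[u^{-1}]$ is a bijection.
\item[(ii)] Assume that $j>0$, $y\in Z_j((u))$ and $P(y)\in L_j$. Then $\eps(y)\in\kappa[[u]]$, $rP(y)\in Z_{pj}$, and $\eps(rP(y))$ is the $p$-th power of the constant term of $\eps(y)$.
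\end{itemize}
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:Smith}, $\beta(p^\nu)\geq p^\nu\beta(1)$, and the bounded sequence $\sigma(p^\nu)/p^\nu$ is non-decreasing. Since bar lengths are Lipschitz,
\begin{equation}
\label{eq:bars}
\beta(jk)\geq |j|p^\nu\beta(1)-O(1),\qquad \sigma(pjk)=p\sigma(jk)+o(p^\nu).
\end{equation}
Hence the differentials of $C_{jk}$ and $E_{pjk}$ vanish over $\kappa$, and the cohomology of $E_{pjk}\otimes\kappa$ is free over $\kappa[[u]][\theta]/(\theta^2)$ with basis $x^{pjk}$. By \eqref{eq:localP}, the determinant of $P$ lies in $\kappa_0[[u]]$ and reduces to a non-zero monomial modulo the maximal ideal of $\kappa_0$. This proves (i).

To prove (ii), pick a minor of size $b$ of the differential of $C_{pjk}$ with valuation $\sigma(pjk)$. Let $\Delta$ be the minor of $d_\eq$ of size $2b$ which uses the same rows and columns in both blocks. Its constant term has valuation $2\sigma(pjk)$. By Lemma \ref{lem:Smith} and \eqref{eq:bars}, $\Delta$ is the product of $T^{2p\sigma(jk)}$ and a unit of $\CO[[u]]$. Thus it divides every minor of size $2b$.

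By Cramer's rule, the kernel $\CK$ of $d_\eq$ over $\CO[[u]]$ is then a graph over the $2(\ell-b)$ coordinates not used as columns of $\Delta$. Likewise, the kernel of $d$ on $C_{pjk}\otimes\CO$ is a graph over the corresponding $\ell-b$ coordinates, and $r$ maps $\CK$ onto it. Therefore, the reduction $\bar\CK$ of $\CK$ to $\kappa$ is a $\theta$-invariant direct summand of rank $2(\ell-b)$, and $r(\bar\CK)=Z_{pj}$ has dimension $\ell-b$. It follows that $\bar\CK$ is free over $\kappa[[u]][\theta]/(\theta^2)$, and that $L'=\bar\CK/\theta\bar\CK$ is a direct summand of $L_j$ of rank $\ell-b$. As $P(Z_j)\subset L'$ and $\dim Z_j=\ell-b$, we conclude that
\[
L'=L_j\cap P\big(Z_j((u))\big).
\]

Let $\eps_\eq$ be the functional on $\CK$ obtained by composing the equivariant PSS map with $\eps$ and setting $\theta=0$. It takes values in $T^{-Cp^\nu}\CO[[u]]$ for some $C$, vanishes on $\theta\CK$, and has constant term $\eps\circ r$. For a tame cocycle $z$, we have $\eps_\eq(P(z))=\eps(z)^p\in\CO$ by \eqref{eq:nonuni}. When $z$ ranges over a basis of the cocycles, the elements $P(z)$ and $\theta P(z)$ span a submodule of $\CK$ whose determinant has non-zero image in $\kappa[[u]]$. The product of this determinant with any value of $\eps_\eq$ lies in $\CO[[u]]$. The Gauss valuation associated with $\lim p^{-\nu}\val$ is multiplicative on bounded power series, and so $\eps_\eq(\CK)\subset\CO[[u]]$.

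Thus $\eps_\eq$ descends to a functional $L'\to\kappa[[u]]$ with constant term $\eps\circ r$, and $\eps_\eq(P(y))=\Fr\eps(y)$. This proves (ii).
\end{proof}

Finally, write $A=V_0^\ev$ and define $\CE\in A[[u]]$ by
\[
\int\QS(a)\big|_{\theta=0}=\Fr\int\CE a\quad\text{for all } a\in A.
\]
This series plays the role of the Euler class in the product--coproduct argument of \cite{ShZ}. Taking $a=\varpi$ and using \eqref{eq:nonuni}, we see that $\eps(\CE)=\pm u^D$. Set $\tilde z(u)=z(-u)$. Then \eqref{eq:pair0} reads
\begin{equation}
\label{eq:pair}
\langle P(y),P(z)\rangle=\Fr\int\CE y\tilde z,\qquad y\in V^\ev_{-j}((u)),\quad z\in V^\ev_j((u)).
\end{equation}

\section{Proof of the main theorem}
The proof has four steps. We first set up the algebra $V$, its character $\chi$ and the lattice $\CL$. We then prove a divisibility result, which is needed only when $2N<n$, and use it to bound the poles of $\chi$. In the last step we compare this bound with the indices of the orbits.

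\medskip
\emph{Step 1: The character and the lattice.}
Let $V$ be the direct limit of the spaces $V_j^\ev$, $j\geq0$, under multiplication by $g$. This is a commutative $\kappa$-algebra of dimension at most $\ell$, in which $g$ is identified with $1$. We often use the same letter for an element of $V_j^\ev$ and for its image in $V$. Let $S\subset V$ be the image of $A$. Since $eg=g$, the algebra $S$ is a quotient of $eA$ and hence local.

The images of the spaces $Z_j^\ev$ form a subalgebra of $V$ containing $S$, and $\eps$ is a character of this subalgebra. As $V$ is finite-dimensional and $\kappa$ is algebraically closed, $\eps$ extends to a character
\[
\chi\colon V\to\kappa .
\]
So far nothing depends on the choice of the sequence $k$ of slope one. Given this choice, for $j=p^s$ put
\[
\CL_j=\{y\in V_j^\ev((u))\mid P(y)\in L_j\},
\]
and let $\CL\subset V((u))$ be the union of the images of the $\CL_j$. By \eqref{eq:Q}, $V^\ev_{j'-j}\CL_j\subset\CL_{j'}$ for any two powers $j\leq j'$ of $p$. Therefore, the union is increasing and $\CL$ is a $V[[u]]$-module containing $1$. Also by \eqref{eq:Q}, the formula $\rho(y)=\chi(rP(y))^{1/p}$ defines a functional $\rho\colon\CL\to\kappa$ such that
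\begin{equation}
\label{eq:rho}
\rho(1)=1,\qquad \rho(fy)=\chi(f)(0)\,\rho(y)\quad\text{for } f\in V[[u]] .
\end{equation}

An element of $\CL\cap S((u))$ is represented, for $j$ large, by a series with coefficients in $g^jA\subset Z_j$. Hence Lemma \ref{lem:lattice} (ii) gives
\begin{equation}
\label{eq:S}
y\in\CL\cap S((u))\quad\Longrightarrow\quad \chi(y)\in\kappa[[u]]\ \text{ and }\ \rho(y)=\chi(y)(0).
\end{equation}

Next, let $y,z\in\CL_j$ and $\xi\in V^\ev_{-2j}$. By \eqref{eq:Q} and \eqref{eq:pair},
\begin{equation}
\label{eq:B}
\Fr\int\xi\,\CE y\tilde z=\langle Q_\xi P(y),P(z)\rangle\in\kappa[[u]] .
\end{equation}
Since $\xi$ is arbitrary,
\begin{equation}
\label{eq:q0}
\CE y\tilde z\in V[[u]]\quad\text{for all } y,z\in\CL .
\end{equation}

\medskip
\emph{Step 2: Divisibility.}
For $p=3$ we improve \eqref{eq:q0}.

\begin{Proposition}
\label{prop:div}
If $p=3$, then $\CE y\tilde z\in S[[u]]+u^2V[[u]]$ for all $y,z\in\CL$.
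\end{Proposition}

\begin{proof}
Let $\xi$ be a linear functional on $V$ vanishing on $S$. For $i\geq0$, let $\xi_i\in V_{-i}^\ev$ be Poincar\'e dual to the restriction of $\xi$ to $V_i^\ev$. Then $g\xi_{i+1}=\xi_i$ and $\xi_0=0$. By \eqref{eq:B}, it suffices to show that
\begin{equation}
\label{eq:div}
Q_{\xi_{2j}}L_j\subset u^2L_{-j}\quad\text{for } j=3^s .
\end{equation}
The idea is to redistribute the total weight among the three copies of $\xi$. The distributions form a triangle, and the operation vanishes on its boundary because $\xi_0=0$.

\smallskip
\emph{(a) Representatives of all weights.}
Put $I=7j$. We claim that there are even chains $\xi^{(i)}\in C_{-i}\otimes K$ for $0\leq i\leq Ik$ and odd chains $\eta^{(i)}\in C_{-i+1}\otimes K$ for $1\leq i\leq Ik$, tame uniformly in $i$, with the following properties. The chain $\xi^{(2jk)}$ represents $\xi_{2j}$, we have $\xi^{(0)}=0$, and
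\begin{equation}
\label{eq:family}
d\xi^{(i)}=0,\qquad \cc\,\xi^{(i)}-\xi^{(i-1)}=d\eta^{(i)}
\end{equation}
up to uniformly negligible errors.

Let $J>I$ be a power of $3$, to be specified shortly. Let $h$ be a tame cocycle of weight $(J-I)k$ representing $g^{J-I}$. For $0\leq l\leq Ik$, set $\gamma_l=\cc^l(e*h)$. Let $g'$ be any tame cocycle of weight $l$ representing $e$ in $\HQ^*(M;K)$. Then
\[
\gamma_l-g'*h=d\gamma'\quad\text{with}\quad\val\gamma'\geq -CIp^\nu-o(p^\nu),
\]
where $C$ does not depend on $J$. Indeed, moving $\cc^l$ past the product uses $l$ bounded homotopies, and $\cc^le-g'$ is exact in a complex whose bars have length at most $C(l+1)$. On the other hand, the weight of $\gamma'$ is within $Ik$ of $Jk$. By \eqref{eq:bars} and the Lipschitz property, $d$ raises its valuation by at least $(J\beta(1)-CI)p^\nu-O(1)$. Hence $\gamma_l-g'*h$ is negligible when $J$ is large.

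Taking $g'=g_l$ from \eqref{eq:gk}, we see that the cocycles $\gamma_l$ are uniformly tame. Taking for $g'$ a power of the cocycle defining $g$, we see that $\gamma_{mk}$ represents $g^{J-I+m}$ for $m=0,\ldots,I$.

Now pick a tame even chain $\xi'$ of weight $-Jk$ representing $\xi_J$, and set $\xi^{(i)}=\gamma_{Ik-i}*\xi'$. Since $d\xi'$ is negligible and $\cc\gamma_l=\gamma_{l+1}$, the bounded homotopy between $\cc(\,\cdot*\cdot\,)$ and $\cc(\cdot)*\cdot$ provides chains $\eta^{(i)}$ satisfying \eqref{eq:family}. The chain $\xi^{(mk)}$ represents $g^{J-m}\xi_J=\xi_m$. In particular, $\xi^{(0)}$ is the differential of a tame chain up to a negligible error. Absorbing this chain into $\eta^{(1)}$, we can replace $\xi^{(0)}$ by zero. The claim is proved.

Let $\CT$ be the telescope of the maps $\cc$ over the interval $[0,Ik]$. It has a copy of $C_{-i}\otimes K$ over the vertex $i$ and a shifted copy of the same complex over the edge $[i-1,i]$, attached by the identity and by $\cc$. The chains just constructed amount to an even, tame map
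\[
\Xi\colon C_*\big([0,Ik],\{0\}\big)\to\CT
\]
from relative cellular chains. It sends each cell to the part of $\CT$ over its closure, and it is a chain map up to a negligible error.

\smallskip
\emph{(b) A triangle of operations.}
Set $m=2jk+3$. Let $X\subset[0,Ik]^3$ be the union of the unit squares
\[
v+[0,1]\mathbf e_a+[0,1]\mathbf e_{a'},\qquad a\neq a',\quad v\in\Z_{\geq0}^3,\quad v_1+v_2+v_3=3m,
\]
where the $\mathbf e_a$ are the coordinate vectors. Projected along the diagonal, the three squares at $v$ form a hexagon, and these hexagons form a triangular piece of the honeycomb. Thus $X$ is a disk. Cyclic permutations of the coordinates rotate it about the vertex $o=(m,m,m)$, and transpositions reverse its orientation. Let $a''$ be the third index. The outer edge from $v+\mathbf e_a$ to $v+\mathbf e_a+\mathbf e_{a'}$ is shared with the hexagon at $v+\mathbf e_a-\mathbf e_{a''}$ unless $v_{a''}=0$. Hence $\partial X$ lies in the union of the coordinate planes.

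Consider the sphere with an input of weight $3jk$ at the origin, the output of weight $-3jk$ at infinity, and inputs at the cube roots of unity $z_1,z_2,z_3$ with symmetric markers. For each vertex $v$ of $X$, choose a phase function $F_v$ with weight $-v_a$ at $z_a$. It has $9$, $10$ or $11$ zeros. By (C), such functions exist and can be chosen $\Z_3$-equivariantly. (At $o$, we average.) Define $F_t$ for all $t\in X$ by bilinear interpolation over each square.

Take an open cell of $X$ and let $v$ be its largest vertex. Over this cell, $F_t$ is a phase function with weights $-v_a$, because the leading coefficients are positive and cannot cancel. As $t_a\to v_a-1$, the leading coefficient at $z_a$ goes to zero while the next one has a positive limit. Thus exactly one zero of $F_t$ falls into $z_a$. After rescaling, a cylinder with the phase function $w^{-v_a}(1+w)$ breaks off, and this cylinder defines $\cc$. Choosing the cut-off functions and perturbations inductively over the cells, compatibly with this breaking, we obtain a chain map
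\[
\CT^{\otimes3}|_X\otimes C_{3jk}\to C_{-3jk}\otimes K ;
\]
cf.\ the operations on telescopes in \cite{AS}. It is bounded, since there are never more than $11$ zeros. The map $\Xi^{\otimes 3}$ vanishes on the cells lying in the coordinate planes. Composing with it, we get a tame map
\[
\Psi\colon C_*(X,\partial X)\otimes C_{3jk}\to C_{-3jk}\otimes K,
\]
which is a chain map up to a negligible error. The number of cells grows with $\nu$, but this is harmless because the valuation is non-Archimedean.

\smallskip
\emph{(c) Two factors of $u$.}
Since $\Xi$ is even, $\Xi^{\otimes3}$ commutes with all permutations. The family $F_t$ is $\Z_3$-equivariant, and the fundamental cycle $[X]$ is $\Z_3$-invariant. Hence the Borel construction for this family gives an operation $\Pi\colon L_j\to L_{-j}$ with
\[
r\Pi(y)=\pm\Psi\big([X]\otimes r(y)\big).
\]
The Borel construction for the fixed vertex $o$ gives $Q_{\xi_{2j}}$. Indeed, by (C) we can move the nine zeros of $F_o$ equivariantly into the three inputs, and $\cc^3\xi^{(m)}$ represents $\xi_{2j}$.

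In the equivariant complex of $C_*(X,\partial X)$, the class of $o$ is equal to $\pm u[X]$, because $\pm u$ is the Euler class of the rotation representation. This is the localization relation on the sphere $X/\partial X$ from \cite[Sect.\ 2]{SW}, and as in that paper it yields
\[
Q_{\xi_{2j}}=\pm u\,\Pi .
\]

It remains to show that $r\Pi=0$. Let $\varsigma$ be the transposition of the first two coordinates. The map $\Psi\circ\varsigma$ is defined in the same way as $\Psi$, but with the labels of $z_1$ and $z_2$ exchanged. Join the two configurations of punctures with markers by a path. By (C), the functions $F_v$ extend along the path, and we interpolate them over $X$ as before. This gives a tame homotopy between $\Psi$ and $\Psi\circ\varsigma$, up to a negligible error. As $\varsigma[X]=-[X]$, we obtain $2r\Pi=0$. By Lemma \ref{lem:lattice} (i), $\Pi(L_j)\subset uL_{-j}$, which proves \eqref{eq:div}.
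\end{proof}

\medskip
\emph{Step 3: The poles of $\chi$.}
Let $a\geq0$ be the largest order of a pole of $\chi(y)$ for $y\in\CL$. It is finite: by \eqref{eq:q0} and the identity $\chi(\CE)=\pm u^D$, we have $2a\leq D$.

\begin{Proposition}
\label{prop:pole}
For every character $\chi$ extending $\eps$ and every sequence $k$ of slope one, we have $a<(p-1)N$.
\end{Proposition}

\begin{proof}
Set $q=0$ if $2N\geq n$, and $q=2$ in the remaining case $n=3$, $N=1$, $p=3$. By \eqref{eq:q0} and Proposition \ref{prop:div},
\begin{equation}
\label{eq:q}
\CE y\tilde z\in S[[u]]+u^qV[[u]]\quad\text{for all } y,z\in\CL .
\end{equation}
We will show that either $a=0$ or $2a<D-q$. This proves the proposition, since $D-q\leq 2(p-1)N$ in both cases.

Assume that $a>0$, and pick $y\in\CL$ such that $\chi(y)$ has a pole of order $a$. Consider the conductor $\mathfrak a=\{v\in V\mid vV\subset S\}$, an ideal of $V$ contained in $S$. For $v\in\mathfrak a$ we have $vy\in\CL\cap S((u))$, so $\chi(v)\chi(y)$ has no pole by \eqref{eq:S}. Thus $\chi(\mathfrak a)=0$.

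Since $\CL$ is a $V$-module, the coefficients of $u^i$, $i<q$, in \eqref{eq:q} actually lie in $\mathfrak a$. Therefore,
\[
\CE\tilde y=f'+u^qf,\qquad \CE y\tilde y=h'+u^qh,
\]
where $f',h'\in\mathfrak a[u]$ and $f,h\in V[[u]]$. The series $\chi(h)$ and $\chi(f)$ have orders $D-2a-q$ and $D-a-q$, respectively. In particular, $2a\leq D-q$.

Suppose that equality holds. Then $\chi(h)(0)\neq0$ and $\chi(f)(0)=0$, and so $\rho(h-fy)\neq0$ by \eqref{eq:rho}. However, $h'+u^qh=(f'+u^qf)y$, and thus
\[
h-fy=u^{-q}(f'y-h')\in\CL\cap\mathfrak a((u)).
\]
By \eqref{eq:S}, $\rho(h-fy)=\chi(h-fy)(0)=0$. This contradiction finishes the proof.
\end{proof}

\medskip
\emph{Step 4: The leading orbit.}
Fix $\chi$, and let $\chi^0$ be its composition with the projection of $V$ onto the part of degree zero. Since $p\nmid N$, this is the average of the characters $v\mapsto\zeta^{|v|/2}\chi(v)$ over $\zeta^N=1$, each of which extends $\eps$. Hence $\chi^0(\CE y)=\pm u^D\chi^0(y)$, and the poles of $\chi^0$ on $\CL$ have order less than $(p-1)N$ by Proposition \ref{prop:pole}.

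Let $k$ be a sequence of slope one and let $j=p^s$. The values $\chi^0(x^{jk})\in\kappa$ are not all zero, because $\chi^0(g^j)=1$. We call a fixed point $x$ \emph{leading} for $jk$ if $\lambda=\chi^0(x^{jk})$ generates the $\kappa_0$-module spanned by these values. In this case $|x^{jk}|=0$.

For each fixed point $x'$ with $x'^{jk}$ even, let $y_{x'}\in\CL_j$ be defined by $P(y_{x'})=x'^{pjk}$. Let $\psi\in V^\ev_{-j}$ be Poincar\'e dual to $\lambda^{-1}\chi^0$. The coefficients of $\psi$ lie in $\kappa_0$, and they are units exactly at the leading points. By \eqref{eq:pair},
\[
\big\langle P(\psi),x'^{pjk}\big\rangle=\pm u^D\Fr\big(\lambda^{-1}\chi^0(\tilde y_{x'})\big).
\]
Computing the left hand side from \eqref{eq:localP} and using $\tau_{-jk}=D-\tau_{jk}$, we arrive at the following statement.
\begin{itemize}
\item[(L)] The series $\lambda^{-1}\chi^0(y_{x'})$ has coefficients in $\kappa_0$. Modulo the maximal ideal of $\kappa_0$, it is a non-zero multiple of $u^{-\tau_{jk}(x')}$ if $x'$ is leading, and zero otherwise.
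\end{itemize}
In particular,
\begin{equation}
\label{eq:lead}
\tau_{k}(x)<(p-1)N\quad\text{if $x$ is leading for $k$.}
\end{equation}

We now choose the sequences. Let $\Theta$ be the point of a torus whose coordinates are all the rotation numbers $\alpha_i(x)$ and all the numbers $\hat\mu(\bar x)/2N$, taken modulo one. Fix a small $\eta>0$. There is an integer $l>0$ such that all coordinates of $l\Theta$ are within $4^{-\ell}\eta$ of zero. For a rotation number $\alpha$, let $\alpha'\neq0$ be the small real number congruent to $l\alpha$. The return times of a rotation of a torus to a neighborhood of a point of its orbit have bounded gaps. Hence for each $m=0,\ldots,\ell$ there is a sequence $k^{(m)}$ of slope one such that all coordinates of $k^{(m)}\Theta$ are within $2\eta$ of zero and
\begin{equation}
\label{eq:km}
k^{(m)}\alpha\ \text{ is within } |\alpha'|/2\ \text{ of }\ 4^m\alpha'\ \text{ modulo one, for every rotation number } \alpha .
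\end{equation}

Let $x$ be leading for $k=k^{(m)}$, and put
\[
\delta=\frac{n-n_x}{2}+\#\{i\mid\alpha_i(x)'<0\}.
\]
If $\eta$ is small enough, \eqref{eq:delta} and $|x^k|=0$ show that $\delta$ is an integer divisible by $N$, and \eqref{eq:tau} shows that $\tau_k(x)=(p-1)\delta$. By \eqref{eq:lead}, $\delta=0$. In other words, $n_x=n$ and all $\alpha_i(x)'$ are positive.

There are $\ell+1$ sequences and only $\ell$ fixed points. Thus the same point $x$ is leading for $k=k^{(m)}$ and for $k'=k^{(m')}$ with $m<m'$. By \eqref{eq:km}, $\{k'\alpha_i(x)\}>2\{k\alpha_i(x)\}$ for all $i$. The sequence $k''=k'-2k$ has slope $-1$, and
\[
\delta_{2k}(x)=2\delta_k(x),\qquad \delta_{2k}(x)+\delta_{k''}(x)=\delta_{k'}(x).
\]
Therefore, by \eqref{eq:localprod},
\[
(x^k*x^k)*x^{k''}=\pm x^{k'}+\ldots .
\]
As $x$ is leading for $k'$, the functional $\chi^0$ does not vanish on this element. All three factors have degree zero, and so $\chi(x^kx^kx^{k''})\neq0$. Consequently, the element $a_0=gx^{k''}\in A$ satisfies $\chi(a_0)\neq0$. It is then invertible in the local algebra $S$. For every $v\in V_j^\ev$ we have, in $V$,
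\[
a_0^jv=(x^{k''})^jv\in S,
\]
because the product on the right has slope zero. It follows that $V=S$.

We can now finish along the lines of \cite[Sect.\ 4]{CGG:St}. Since $V=S$, we have $\chi^0=\chi$, and \eqref{eq:S} applies to all of $\CL$. Thus, for every $j=p^s$, the series $\chi(y_{x'})$ has no pole and its constant term is $\rho(y_{x'})=\chi(x'^{pjk})^{1/p}$. Comparing this with (L), we see that a point $x$ which is leading for $jk$ has $\tau_{jk}(x)=0$ and is also leading for $pjk$. By induction, $\tau_{p^sk}(x)=0$ for all $s\geq0$. By \eqref{eq:tau}, $\{p^sk\alpha_1(x)\}<1/p$ for all $s$, and hence $\{k\alpha_1(x)\}<p^{-s}$ for all $s$. This is impossible, since $\{k\alpha_1(x)\}\geq\alpha_1(x)'/2>0$ by \eqref{eq:km}.

Hence \eqref{eq:nonuni} cannot hold, and $M$ is uniruled. \hfill$\qed$

\begin{Remark}
Proposition \ref{prop:div} holds in all dimensions, and so the proof also applies to weakly monotone manifolds with $2N=n-1$ and $3\nmid N$. Apart from weak monotonicity, the hypothesis on $n$ and $N$ is used only in Proposition \ref{prop:pole}. To extend Theorem \ref{thm:main} to all weakly monotone manifolds, it would therefore suffice to prove that proposition for a single odd prime $p\nmid N$. We do not know how to do this in general.
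\end{Remark}

\end{document}
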